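\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\Nscr}{\mathcal N}
\newcommand{\Hscr}{\mathcal H}
\newcommand{\Dscr}{\mathcal D}

\begin{document}

\begin{frontmatter}
\title{Observability and stabilization of the Schr\"odinger and plate
equations from sets of measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schr\"odinger equation on the square torus is known to be exactly
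observable from every set of positive area. We study observation sets
of area zero. We prove that any subset of positive length of a curved
arc gives exact observability in every positive time and for every
bounded real potential, up to the finite dimensional space spanned by
the eigenfunctions that vanish on this set. The same holds for every
$L^2$ density with respect to a measure whose Fourier coefficients
decay like a power. We also find how much Fourier decay of the
observation measure is needed: the rate
$\exp(-K\log|k|/\log\log|k|)$ is sufficient if $K>\log 4$ and
insufficient if $K<\log 4$. As an application, a hinged square plate is
exponentially stabilized by a damper placed on an arbitrarily short
circular arc. The proofs combine divisibility arguments in the Gaussian
integers with a reduction to one dimensional problems.
\end{abstract}
\end{frontmatter}

\section{Notation}\label{notation}

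The torus $\T^2=\R^2/(2\pi\Z)^2$ carries its Haar probability measure.
We put $X=L^2(\T^2)$, with norm $\|\cdot\|$ and orthonormal basis
$e_\xi(x)={\rm e}^{i\xi\cdot x}$, $\xi\in\Z^2$. The Sobolev space of
order two on $\T^2$ is denoted by $\Hscr^2$; it is continuously
embedded in $C(\T^2)$. For $A\subset\Z^2$, $X_A$ is the closed span of
$\{e_\xi\mid\xi\in A\}$ and $\Pi_A$ is the orthogonal projection onto
$X_A$.

All measures are finite Borel measures. For a measure $\nu$ on $\T^2$
(positive, in the second formula) we write
$$ \widehat\nu(k)=\int_{\T^2}{\rm e}^{-ik\cdot x}\dd\nu(x),\qquad
   \|f\|_\nu=\|f\|_{L^2(\nu)}.$$

For integers $n\geq0$ and real numbers $E$ and $W\geq1$ we set
$$ S_n=\{\xi\in\Z^2\mid |\xi|^2=n\},\qquad
   \Lambda(E,W)=\{\xi\in\Z^2\mid \big||\xi|^2-E\big|\leq W\}.$$
The \emph{shell} $\Lambda(E,W)$ is a union of at most $3W$ sets $S_n$.
A vector $w\in\Z^2$ is \emph{primitive} if its coordinates are coprime.
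A \emph{lattice line} of direction $w$ is a set $\xi_0+\Z w$, with
$\xi_0\in\Z^2$ and $w$ primitive. When speaking of divisibility, we
identify $\Z^2$ with $\Z[i]$.

Finally, $L(r)=\log r/\log\log r$ for $r\geq16$ and $L(r)=L(16)$ for
$0\leq r<16$. This function is nondecreasing, and
\begin{equation}\label{Lprop}
   L(r^2)\leq 2L(r),\qquad L(ar)\leq L(r)+\log a
   \qquad(r\geq0,\ a\geq1).
\end{equation}

\section{The observed Schr\"odinger equation and its well-posedness}
\label{model}

Let $V\in L^\infty(\T^2)$ be real valued and let $H=-\Delta+V$, with
domain $\Hscr^2$. Given a nonzero positive measure $\nu$ on $\T^2$, we
consider the system
\begin{equation}\label{system}
   i\dot z(t)=Hz(t),\qquad z(0)=z_0,\qquad y(t)=z(t)\ \mbox{ in }L^2(\nu).
\end{equation}
The measure describes the sensor. If it is arclength on a curve, then
$y$ is the trace of the state on this curve.

For absolutely continuous $\nu$ the observability of \eqref{system} is
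well understood. Jaffard \cite{Jaffard} showed that, when $V=0$, any
nonempty open set is sufficient in any positive time. Potentials were
included by Burq and Zworski \cite{BZ12}, Anantharaman and Maci\`a
\cite{AM}, and Bourgain, Burq and Zworski \cite{BBZ}. Sets of positive
area were treated by Burq and Zworski \cite{BZ19}, see also Le Balc'h
and Martin \cite{LM} and Burq and Zhu \cite{BurqZhu}. We are interested
in what remains of this theory when $\nu$ is singular. We shall use one
of the following assumptions.

\begin{itemize}
\item[(F1)] There exist $K>\log4$ and $C>0$ such that
   $|\widehat\nu(k)|\leq C{\rm e}^{-KL(|k|)}$ for all $k\in\Z^2$.
\item[(F2)] We have $\nu=b\mu$, where $\mu$ is a positive measure with
   $|\widehat\mu(k)|\leq C(1+|k|)^{-\alpha}$ for some $C,\alpha>0$, and
   $0\leq b\in L^2(\mu)$.
\end{itemize}

\begin{remark}\label{examples}
Let $\Gamma$ be a compact smooth arc whose curvature never vanishes. By
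van der Corput's lemma, arclength on $\Gamma$ is a measure $\mu$ as in
(F2), with $\alpha=\frac12$. Hence arclength on \emph{any} Borel subset
of $\Gamma$ of positive length satisfies (F2). No rate of decay is
required of $\widehat\nu$ itself in (F2). Measures $\mu$ as in (F2) also
exist on compact sets of arbitrarily small Hausdorff dimension, see
Kahane \cite{Kahane}.
\end{remark}

For singular $\nu$ the output is defined a priori only when
$z_0\in\Hscr^2$. The next result, proved in Section \ref{proofs}, says
that the observation operator is admissible, in the terminology of
\cite{TW}.

\begin{theorem}\label{th_adm}
Assume that $\nu$ satisfies {\rm(F1)} or {\rm(F2)}. Then for every
$T>0$ there exists $C_T>0$ such that
$$ \int_0^T\|{\rm e}^{-itH}z_0\|_\nu^2\dd t\leq C_T\|z_0\|^2
   \qquad(z_0\in\Hscr^2).$$
\end{theorem}

The map $z_0\mapsto y$ therefore extends continuously from $X$ to
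$L^2([0,T];L^2(\nu))$. Integrals like the one above are always
understood through this extension.

\section{Statement of the main results}\label{main}

\begin{definition}
The system \eqref{system} is \emph{exactly observable in time $T$} on a
subspace $Y\subset X$ if there exists $c>0$ such that
$$ \int_0^T\|{\rm e}^{-itH}z_0\|_\nu^2\dd t\geq c\|z_0\|^2
   \qquad(z_0\in Y).$$
We denote by $\Nscr$ the span of those eigenfunctions of $H$ which
vanish $\nu$-almost everywhere.
\end{definition}

The space $\Nscr$ need not be trivial, since a curved arc can be part of
a nodal line. Our first main result shows that this is the only
obstruction.

\begin{theorem}\label{th_main}
\begin{enumerate}
\item Assume that $\nu$ satisfies {\rm(F1)} or {\rm(F2)}. Then $\Nscr$
   is finite dimensional and \eqref{system} is exactly observable on
   $\Nscr^\perp$ in every time $T>0$. In particular, it is exactly
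   observable on $X$ in every time if and only if no eigenfunction of
   $H$ vanishes $\nu$-almost everywhere.
\item The constant $\log4$ in {\rm(F1)} cannot be lowered. For every
   $K\in(0,\log4)$ there exist a nonzero positive measure $\nu$, with
   $|\widehat\nu(k)|\leq{\rm e}^{-KL(|k|)}$ for $k\neq0$, and
   eigenfunctions $\varphi_m$ of $-\Delta$, with eigenvalues tending to
   infinity, such that $\|\varphi_m\|=1$ and $\|\varphi_m\|_\nu\to0$.
\end{enumerate}
\end{theorem}

By duality \cite[Chapter 11]{TW}, if $\Nscr=\{0\}$ in the first
assertion, then the equation $i\dot z=Hz+u\nu$ is exactly controllable
in $X$, in any time $T>0$, with controls $u\in L^2([0,T];L^2(\nu))$.
Taking an eigenfunction as initial state in Theorems \ref{th_adm} and
\ref{th_main}, we also obtain:

\begin{corollary}\label{cor_eig}
Under {\rm(F1)} or {\rm(F2)} there exist $c,C>0$ such that every
eigenfunction $\varphi$ of $-\Delta+V$ with a sufficiently large
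eigenvalue satisfies
$c\|\varphi\|\leq\|\varphi\|_\nu\leq C\|\varphi\|$.
\end{corollary}

Our second main result concerns a hinged plate occupying the square
$\Omega=(0,\pi)^2$, which we regard as a subset of $\T^2$. For a nonzero
positive measure $\nu$ on $\Omega$, the damped plate is described by
\begin{equation}\label{plate}
   \ddot p+\Delta^2p+\dot p\,\nu=0\ \mbox{ in }\Omega,\qquad
   p=\Delta p=0\ \mbox{ on }\partial\Omega .
\end{equation}
These equations define a contraction semigroup on the energy space
$(\Hscr^2(\Omega)\cap\Hscr^1_0(\Omega))\times L^2(\Omega)$.

\begin{theorem}\label{th_plate}
Assume that $\nu$ satisfies {\rm(F1)}, or {\rm(F2)} with
$b\in L^\infty(\mu)$. Then \eqref{plate} is exponentially stable if and
only if no eigenfunction of the Dirichlet Laplacian on $\Omega$ vanishes
$\nu$-almost everywhere.
\end{theorem}

\begin{remark}\label{circle}
Let $\nu$ be arclength on a subset of positive length of a circle, with
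center $x_0$ and radius $r$. Then no nonzero trigonometric polynomial
$\sum a_\xi e_\xi$ vanishes $\nu$-almost everywhere. Otherwise the
holomorphic function
$$ \zeta\mapsto\sum a_\xi e_\xi(x_0)
   \exp\Big(\frac{ir}{2}\big(\overline\xi\zeta+\xi/\zeta\big)\Big)$$
would vanish for all $\zeta\neq0$. But if $\xi_*$ is a frequency of
largest modulus (which we may assume nonzero), then its term dominates
all the others along $\zeta=-i\rho\xi_*$, $\rho\to\infty$. For such
measures, therefore, the free Schr\"odinger equation is always exactly
observable and the plate is always exponentially stable.

Curvature cannot be dropped from Remark \ref{examples}. For a segment
through $x_0$ with direction $\omega$, Dirichlet's approximation theorem
gives $k_m\in\Z^2$ with $|k_m|\to\infty$ and $k_m\cdot\omega\to0$. The
eigenfunctions $\sin(k_m\cdot(x-x_0))$ then tend to zero uniformly on
the segment.
\end{remark}

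\begin{remark}
The closest earlier results deal with eigenfunctions of the Laplacian.
Bourgain and Rudnick \cite{BR12} proved Corollary \ref{cor_eig} for
$V=0$ and arclength on a curved arc. Burq, Germain, Sorella and Zhu
\cite{BGSZ} studied the same two inequalities for general measures, in
particular under power decay of the Fourier coefficients, with
applications to the free Schr\"odinger equation. By Parseval's identity
in time, such inequalities correspond to the case $V=0$, $T\geq2\pi$ of
our problem. To our knowledge, observability from singular measures with
a potential and in arbitrary time, the case of measurable subsets of an
arc, the threshold $\log4$ and Theorem \ref{th_plate} have not been
obtained before.

In the negative direction, Yu and Huang \cite{YH} show that Schr\"odinger
observability can fail on fractal sets. For the wave equation, Jaffard,
Tucsnak and Zuazua \cite{JTZ} proved that damping on an interior curve
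of a strictly convex domain never gives uniform decay. The positive
results of Galkowski and L\'eautaud \cite{GL} for waves use both Cauchy
data and a geometric control condition. Neither is needed here.
\end{remark}

\begin{remark}
Our arguments rely on the arithmetic of $\Z[i]$. We do not treat
irrational tori, and we do not decide the borderline case $K=\log4$.
\end{remark}

\section{Some background on lattice points on circles}\label{lattice}

We start from an observation of Jarn\'{\i}k \cite{Jarnik}. The product
of the sides of a triangle inscribed in a circle of radius $\lambda$
equals $4\lambda$ times its area, and a lattice triangle has area at
least $\frac12$. Hence, with $\lambda=\sqrt n$,
\begin{equation}\label{jarnik}
   \mbox{a subset of $S_n$ of diameter at most $\lambda^{1/3}$ has at
   most two points.}
\end{equation}
The next two lemmas use the fact that nearby Gaussian integers have no
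large common divisor, an idea familiar from the work of Cilleruelo and
C\'ordoba \cite{CC}. It is important for us that the first bound does
not depend on $n$.

\begin{lemma}\label{count}
For every $K'>\log4$ there exists $C>0$ such that, for all $n\geq0$ and
$r\geq1$, a set $A\subset S_n$ of diameter at most $r$ has at most
$C{\rm e}^{K'L(r)}$ points.
\end{lemma}

\begin{proof}
Let $\tau(m)$ be the number of divisors of $m\geq1$. We recall that
$\#S_m\leq4\tau(m)$ and that, since $K'/2>\log 2$, we have
$\tau(m)\leq C{\rm e}^{K'L(m)/2}$, see \cite[Theorems 278 and 317]{HW}.
By \eqref{Lprop},
\begin{equation}\label{wigert}
   \tau(m)\leq C{\rm e}^{K'L(r)}\qquad(1\leq m\leq r^2).
\end{equation}
This settles the case $n\leq r^2$. Suppose that $n>r^2$ and
$S_n\neq\emptyset$. Then $n=q_1\cdots q_s$, where each $q_j$ is $2$, a
prime congruent to $1$ modulo $4$, or the square of a prime congruent to
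$3$ modulo $4$. Every $\xi\in S_n$ is a product of Gaussian primes of
norms $q_1,\dots,q_s$. Let $j$ be the first index for which
$m=q_1\cdots q_j>r^2$. Each $\xi\in A$ has a divisor $g(\xi)\in S_m$. If
$g(\xi)=g(\xi')$, then $\xi-\xi'$ has a divisor of modulus larger than
$r$, so that $\xi=\xi'$. Thus
$$ \#A\leq\#S_m\leq4\tau(q_j)\tau(m/q_j)\leq12\,\tau(m/q_j),$$
and \eqref{wigert} applies to $m/q_j$.
\end{proof}

\begin{corollary}\label{tail}
Let $\sigma$ be a complex measure which satisfies the bound in
{\rm(F1)}. Then there exist $c,C>0$ such that
$$ \sum_{\xi'\in S_n,\ |\xi-\xi'|\geq R}
   |\widehat\sigma(\pm(\xi-\xi'))|\leq C{\rm e}^{-cL(R)}
   \qquad(\xi\in\Z^2,\ n\geq0,\ R\geq1).$$
\end{corollary}

\begin{proof}
Fix $K'\in(\log4,K)$ and put $c=(K-K')/2$. By Lemma \ref{count} and
\eqref{Lprop}, the points with $2^jR\leq|\xi-\xi'|<2^{j+1}R$ contribute
at most
$$ C{\rm e}^{-2cL(2^jR)}\leq C{\rm e}^{-cL(2^j)}{\rm e}^{-cL(R)}.$$
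Since $L(2^j)$ is of order $j/\log j$, we can sum over $j\geq0$.
\end{proof}

A nonzero vector is the sum of at most one unordered pair of points of
$S_n$. We need a version of this fact which tolerates errors.

\begin{lemma}\label{sums}
Put $\lambda=\sqrt n$, $r=\lambda^{1/300}$ and
$$ \Sigma_n=\Big\{\xi+\xi'\ \Big|\ \xi,\xi'\in S_n,\
   \tfrac18\lambda^{1/3}\leq|\xi+\xi'|\leq\sqrt3\,\lambda\Big\}.$$
If $n$ is large enough, then every set $B\subset\Sigma_n$ of diameter at
most $2r$ has at most $28$ points.
\end{lemma}

\begin{proof}
Write $s=\xi+\xi'\in B$ as $s=gw$, with $g$ a positive integer and $w$
primitive. We call $w$ the direction of $s$. The vector $t=\xi-\xi'$ is
orthogonal to $s$, and $|t|^2=4\lambda^2-|s|^2\geq\lambda^2$. Exchanging
$\xi$ and $\xi'$ if necessary, we have $t=ihw$ with $h$ a positive
integer. Hence $2\xi=(g+ih)w$. Since $\xi\overline\xi=n$, it follows
that $w$ divides $2n$.

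If $s_1,s_2\in B$ have the same direction, then
$$ |t_1-t_2|=\frac{\big||s_1|^2-|s_2|^2\big|}{|t_1|+|t_2|}\leq4r,$$
so that $|\xi_1-\xi_2|\leq3r$. Moreover, $s$ is determined by $w$ and
$\xi$. By \eqref{jarnik}, each direction occurs at most twice in $B$.

Now let $s_1,s_2\in B$ have different directions $w_1,w_2$. For large
$n$ these cannot be opposite, so that
$g_1g_2\leq|\det(s_1,s_2)|\leq2r|s_1|$. Therefore
$$ |w_1||w_2|=\frac{|s_1||s_2|}{g_1g_2}\geq\frac{\lambda^{1/3}}{16r}.$$
Consequently all the directions occurring in $B$, with at most one
exception, satisfy $|w|\geq\lambda^{1/6}/(4\sqrt r)$. In addition
$|\gcd(w_1,w_2)|\leq2r$, because this Gaussian integer divides
$s_1-s_2\neq0$.

Suppose that there are $14$ non-exceptional directions
$w_1,\dots,w_{14}$. Comparing the exponents of each Gaussian prime, we
see that their product divides
${\rm lcm}(w_1,\dots,w_{14})\prod_{j<l}\gcd(w_j,w_l)$. The least common
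multiple divides $2n$, whence
$$ \Big(\frac{\lambda^{1/6}}{4\sqrt r}\Big)^{14}\leq2\lambda^2(2r)^{91}.$$
This gives $\lambda^{1/3}\leq C\lambda^{98/300}$, which is false for
large $\lambda$. Thus $B$ has at most $14$ directions in all.
\end{proof}

We next group together the frequencies which interact over bounded
times. This decomposition goes back to Bourgain \cite{Bourgain}; for its
use in observability see \cite{BurqZhu,LY}.

\begin{definition}
Let $R\geq1$. Two distinct points $\xi,\xi'\in\Z^2$ are
\emph{$R$-neighbors} if $|\xi-\xi'|\leq R$ and
$\big||\xi|^2-|\xi'|^2\big|\leq R$. The \emph{$R$-clusters} of a set
$A\subset\Z^2$ are the connected components of the resulting graph
on~$A$.
\end{definition}

\begin{lemma}\label{clusters}
Let $R\geq1$.
\begin{enumerate}
\item In a lattice line of direction $w$, the union of the $R$-clusters
   having more than one point is finite. It is empty if $|w|>R$.
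\item There is a finite set $F\subset\Z^2$, which is a union of
   $R$-clusters of $\Z^2$, such that every other $R$-cluster of $\Z^2$
   is contained in a lattice line.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi$ and $\xi+k$ are $R$-neighbors, then
$\big|2\xi\cdot k+|k|^2\big|\leq R$, so that $|\xi\cdot k|\leq R^2$. If
$k$ is a multiple of a primitive $w$, this implies $|w|\leq R$ and
$|\xi\cdot w|\leq R^2$. The first assertion follows.

A point $\xi$ with neighbors in two non-parallel directions belongs, by
Cramer's rule, to the disk $B=\{|\xi|\leq2R^3\}$. Hence all the edges of
a cluster which does not meet $B$ are parallel, and this cluster lies in
a lattice line. Likewise, a path of neighbors whose interior points are
outside $B$ has all its steps parallel to one primitive $w$. Its points
satisfy $|\xi\cdot w|\leq R^2$, so its diameter is at most $2R^2$. The
clusters meeting $B$ are therefore contained in
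$\{|\xi|\leq2R^3+2R^2\}$.
\end{proof}

\section{Restriction estimates and reduction to clusters}
\label{restriction}

For Haar measure, the following estimate is Zygmund's inequality
\cite{Zygmund}. For arclength on a curved arc, Bourgain and Rudnick
\cite{BR15} obtained it with a constant depending on the number of
points of $S_n$ in arcs of length $n^{1/4}$.

\begin{proposition}\label{L4}
Let $\mu$ be as in {\rm(F2)}. There exists $M_4>0$ such that
$$ \|f\|_{L^4(\mu)}\leq M_4\|f\|\qquad(n\geq0,\ f\in X_{S_n}).$$
\end{proposition}

\begin{proof}
We may assume that $n$ is large, and we use the notation of Lemma
\ref{sums}. Write $f=\sum a_\xi e_\xi$ and put
$\beta(\xi)=\max(|a_\xi|,|a_{-\xi}|)$, so that
$\|\beta\|_2^2\leq2\|f\|^2$. With $v=\xi_1+\xi_2+\xi_3+\xi_4$ we have
$$ \int|f|^4\dd\mu\leq C\sum_{\xi_1,\dots,\xi_4\in S_n}
   \beta(\xi_1)\beta(\xi_2)\beta(\xi_3)\beta(\xi_4)(1+|v|)^{-\alpha}.$$
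The terms with $|v|>r$ add up to at most
$r^{-\alpha}(\#S_n)^2\|\beta\|_2^4$. This is bounded by
$C\|\beta\|_2^4$, because $\#S_n=\lambda^{o(1)}$.

Consider the terms with $|v|\leq r$. At the cost of a factor $3$ we may
suppose that $s=\xi_1+\xi_2$ is the shortest of the vectors
$\xi_1+\xi_j$, $j=2,3,4$. From
$$ \sum_{j=2}^4|\xi_1+\xi_j|^2=4\lambda^2+2\xi_1\cdot v\leq6\lambda^2$$
we get $|s|\leq\sqrt2\,\lambda$. The vector $s'=\xi_3+\xi_4$ satisfies
$|s+s'|\leq r$.

If $|s|\leq\frac14\lambda^{1/3}$, then $|s|$ and $|s'|$ are both at most
$\frac12\lambda^{1/3}$. By \eqref{jarnik} and Schur's test, such terms
contribute at most
$$ \Big(\sum_{|\xi+\xi'|\leq\lambda^{1/3}/2}\beta(\xi)\beta(\xi')
   \Big)^2\leq4\|\beta\|_2^4 .$$
In the remaining terms $s,s'\in\Sigma_n$. For $s\in\Sigma_n$ the sum
$\gamma(s)=\sum_{\xi+\xi'=s}\beta(\xi)\beta(\xi')$ has at most two
terms, so that $\sum_{s\in\Sigma_n}\gamma(s)^2\leq2\|\beta\|_2^4$. Lemma
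\ref{sums} and Schur's test now give
$$ \sum_{s,s'\in\Sigma_n,\ |s+s'|\leq r}\gamma(s)\gamma(s')
   \leq56\|\beta\|_2^4,$$
which completes the proof.
\end{proof}

In the rest of this section $\nu$ satisfies (F1) or (F2).

\begin{proposition}\label{shell}
\begin{enumerate}
\item We have $\widehat\nu(k)\to0$ as $|k|\to\infty$.
\item There exists $M>0$ such that $\|f\|_\nu\leq M\|f\|$ for all
   $n\geq0$ and $f\in X_{S_n}$.
\item For all $W\geq1$ and $\e>0$ there exists $R\geq1$ with the
   following property. If $E\in\R$, the sets $A_j\subset\Lambda(E,W)$
   are at mutual distance larger than $R$, and $f=\sum_jf_j$ with
   $f_j\in X_{A_j}$, then
   $$ \Big|\,\|f\|_\nu^2-\sum_j\|f_j\|_\nu^2\,\Big|\leq\e\|f\|^2 .$$
\end{enumerate}
\end{proposition}

\begin{proof}
For $f$ as in the third assertion put $Z=|f|^2-\sum_j|f_j|^2$. If a
complex measure $\sigma$ satisfies the bound in (F1), then Corollary
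\ref{tail} and Schur's test yield
\begin{equation}\label{offdiag}
   \Big|\int Z\dd\sigma\Big|\leq C_\sigma W{\rm e}^{-c_\sigma L(R)}
   \|f\|^2 .
\end{equation}
Under (F1) this proves the third assertion. The second one follows in
the same way from Corollary \ref{tail} with $R=1$, and the first one is
obvious.

Now assume (F2). The second assertion follows from Proposition \ref{L4}
and the Cauchy--Schwarz inequality. Given $\delta>0$, choose a
trigonometric polynomial $b'$ with $\|b-b'\|_{L^2(\mu)}\leq\delta$. The
Fourier coefficients of $\sigma=b'\mu$ decay like a power, and they
differ from those of $\nu$ by at most $\delta\mu(\T^2)^{1/2}$. This gives
the first assertion. Splitting the shell into circles, we obtain from
Proposition \ref{L4} that $\|g\|_{L^4(\mu)}^2\leq3WM_4^2\|g\|^2$ for
$g\in X_{\Lambda(E,W)}$. Applying this to $f$ and to each $f_j$, we get
$$ \Big|\int Z\,(b-b')\dd\mu\Big|\leq6WM_4^2\,\delta\,\|f\|^2 .$$
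We choose first $\delta$ small, and then $R$ large in \eqref{offdiag}.
\end{proof}

Let $f\in\Hscr^2$, $E\in\R$ and $W\geq1$. Write $f=f^\flat+f^\sharp$,
where $f^\flat=\Pi_{\Lambda(E,W)}f$. Since
$\sum_{|n-E|>W}|n-E|^{-2}\leq4/W$, the second assertion above and the
Cauchy--Schwarz inequality give
\begin{equation}\label{split}
   \|f^\flat\|_\nu\leq2MW^{\frac12}\|f\|,\qquad
   \|f^\sharp\|_\nu\leq2MW^{-\frac12}\|(\Delta+E)f\| .
\end{equation}
Now let $v\in C(\R;\Hscr^2)\cap C^1(\R;X)$ have compact support, and put
$\widetilde v(E)=(2\pi)^{-1/2}\int{\rm e}^{itE}v(t)\dd t$. The transform
of $(i\partial_t+\Delta)v$ is $(\Delta+E)\widetilde v(E)$. Hence
\eqref{split} and Plancherel's theorem imply that, for every $W\geq1$,
\begin{equation}\label{trace}
   \|v\|_{L^2(\R;L^2(\nu))}\leq2M\Big(W^{\frac12}\|v\|_{L^2(\R;X)}
   +W^{-\frac12}\|(i\partial_t+\Delta)v\|_{L^2(\R;X)}\Big).
\end{equation}

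For $A\subset\Z^2$ we introduce the self-adjoint operator
$$ H_A=-\Delta+\Pi_AV\Pi_A\quad\mbox{on }X_A,\qquad
   \Dscr(H_A)=\Hscr^2\cap X_A .$$
Fix a real $\theta\in C_c^\infty(\R)$. If $z\in\Dscr(H_A)$ and
$v(t)=\theta(t){\rm e}^{-itH_A}z$, then
\begin{equation}\label{apriori}
   \|v\|_{L^2(\R;X)}+\|(i\partial_t+\Delta)v\|_{L^2(\R;X)}\leq C_0\|z\|,
\end{equation}
where $C_0$ depends only on $\theta$ and $\|V\|_{L^\infty}$. By
\eqref{trace} with $W=1$, the quadratic form
\begin{equation}\label{defQ}
   Q_A(z)=\int_\R\theta(t)^2\|{\rm e}^{-itH_A}z\|_\nu^2\dd t
   \quad\mbox{satisfies}\quad Q_A(z)\leq(2MC_0)^2\|z\|^2 .
\end{equation}
We extend it to $X_A$ by continuity. The next result shows that these
forms are almost additive over clusters, uniformly with respect to $A$.

\begin{proposition}\label{reduction}
For every $\e>0$ there exists $R\geq1$ such that, for all
$A\subset\Z^2$ and $z\in X_A$,
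$$ \Big|Q_A(z)-\sum_BQ_B(\Pi_Bz)\Big|\leq\e\|z\|^2,$$
where $B$ runs over the $R$-clusters of $A$.
\end{proposition}

\begin{proof}
We may take $z\in\Dscr(H_A)$. Let $\theta$ be supported in $[-T,T]$. On
$X_A$ we set
$$ V_1=\Pi_AV\Pi_A,\qquad V_2=\sum_B\Pi_BV\Pi_B,\qquad
   H_j=-\Delta+V_j .$$
Thus $H_1=H_A$, the operator $H_2$ is the direct sum of the operators
$H_B$, and $\|V_j\|\leq\|V\|_{L^\infty}$.

\emph{Step 1.} We show that
\begin{equation}\label{average}
   \sup_{|t|\leq T}\|{\rm e}^{-itH_1}-{\rm e}^{-itH_2}\|\leq\eta(R),
\end{equation}
where $\eta(R)>0$ does not depend on $A$ and tends to zero as
$R\to\infty$.

For $G\in L^\infty(\T^2)$ and $|t|\leq T$ let
$J_G(t)=\int_0^t{\rm e}^{-is\Delta}G{\rm e}^{is\Delta}\dd s$, the
integral being taken in the strong sense. Parseval's identity in time
and Proposition \ref{L4} for Haar measure give
$$ \int_0^{2\pi}\!\!\int_{\T^2}|G|\,|{\rm e}^{is\Delta}f|^2\dd x\dd s
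   =2\pi\sum_n\int_{\T^2}|G|\,|\Pi_{S_n}f|^2\dd x\leq C\|G\|\,\|f\|^2 .$$
By the Cauchy--Schwarz inequality, $\|J_G(t)\|\leq C_T\|G\|$. Define
$$ D_G(t)=\Pi_AJ_G(t)\Pi_A-\sum_B\Pi_BJ_G(t)\Pi_B,$$
so that $\|D_G(t)\|\leq2C_T\|G\|$. Let $P$ be a trigonometric polynomial
with frequencies in $\{|k|\leq R\}$. The matrix entry of $D_P(t)$ at
$(\xi,\xi')$ vanishes unless $\xi$ and $\xi'$ lie in different clusters
and $|\xi-\xi'|\leq R$. In that case $\big||\xi|^2-|\xi'|^2\big|>R$, and
the entry has modulus at most $2|\widehat P(\xi-\xi')|/R$. By Schur's
test,
$$ \|D_V(t)\|\leq2C_T\|V-P\|+\frac2R\sum_k|\widehat P(k)| .$$
Choosing first $P$ and then $R$, we see that $D_V(t)\to0$ as
$R\to\infty$, uniformly in $A$ and $|t|\leq T$.

The unitary operators $U_j(t)={\rm e}^{-it\Delta}{\rm e}^{-itH_j}$ have
the strong derivatives
$\dot U_j=-i{\rm e}^{-it\Delta}V_j{\rm e}^{it\Delta}U_j$. Hence
$\frac{\rm d}{{\rm d}t}(U_2^*U_1)=-iU_2^*\dot D_VU_1$. An integration by
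parts gives
$$ \|U_2(t)^*U_1(t)-I\|\leq(1+2T\|V\|_{L^\infty})
   \sup_{|s|\leq T}\|D_V(s)\|,$$
which proves \eqref{average}.

\emph{Step 2.} Put $v_j(t)=\theta(t){\rm e}^{-itH_j}z$. Both functions
satisfy \eqref{apriori}. For large $R$ we apply \eqref{trace} to
$v_1-v_2$ with $W=1/\eta(R)$, and we obtain
\begin{equation}\label{step2}
   \|v_1-v_2\|_{L^2(\R;L^2(\nu))}\leq C\eta(R)^{\frac12}\|z\| .
\end{equation}

\emph{Step 3.} Fix $W\geq1$. Take $R\geq2W$ so large that the third
assertion of Proposition \ref{shell} holds with $\e=1/W$. Two points of
a shell $\Lambda(E,W)$ which belong to different $R$-clusters of $A$ are
then at distance larger than $R$. For $f=\widetilde v_2(E)$ it follows
that
$$ \Big|\,\|f^\flat\|_\nu-\Big(\sum_B\|\Pi_Bf^\flat\|_\nu^2
   \Big)^{\frac12}\Big|\leq W^{-\frac12}\|f\| .$$
Using the second inequality in \eqref{split} for $f$ and for each
$\Pi_Bf$, we deduce that
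$$ \Big|\,\|f\|_\nu-\Big(\sum_B\|\Pi_Bf\|_\nu^2\Big)^{\frac12}\Big|
   \leq W^{-\frac12}\big(\|f\|+4M\|(\Delta+E)f\|\big).$$
We take the $L^2$ norm with respect to $E$ and note that
$\Pi_Bv_2(t)=\theta(t){\rm e}^{-itH_B}\Pi_Bz$. Together with
\eqref{apriori} and \eqref{step2}, this yields
$$ \Big|Q_A(z)^{\frac12}-\Big(\sum_BQ_B(\Pi_Bz)\Big)^{\frac12}\Big|
   \leq C\big(W^{-\frac12}+\eta(R)^{\frac12}\big)\|z\| .$$
Each term on the left is at most $2MC_0\|z\|$, by \eqref{defQ}. The
result follows by choosing first $W$ and then $R$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{th_adm}]
Apply \eqref{defQ} with $A=\Z^2$ and $\theta=1$ on $[0,T]$.
\end{proof}

Until further notice $\nu$ satisfies (F1) or (F2). For $A\subset\Z^2$ we
denote by $\Nscr_A$ the span of the eigenfunctions of $H_A$ which vanish
$\nu$-almost everywhere. The following lemma is the
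compactness--uniqueness argument of Bardos, Lebeau and Rauch \cite{BLR}.

\begin{lemma}\label{compact}
Let $A\subset\Z^2$. Assume that for every $T>0$ there exist $c>0$ and a
finite set $F$ such that
\begin{equation}\label{weak}
   c\|z\|^2\leq\int_0^T\|{\rm e}^{-itH_A}z\|_\nu^2\dd t+\|\Pi_Fz\|^2
   \qquad(z\in X_A).
\end{equation}
Then $\Nscr_A$ is finite dimensional. Moreover, for every $T>0$ and with
a possibly smaller $c>0$, \eqref{weak} holds without its last term for
all $z\in X_A$ orthogonal to $\Nscr_A$.
\end{lemma}

\begin{proof}
Let $\Psi_T:X_A\to L^2([0,T];L^2(\nu))$ be the output map, which is
bounded by \eqref{defQ}. As $\Pi_F$ is compact, \eqref{weak} implies
that $\ker\Psi_T$ is finite dimensional and that $\Psi_T$ is bounded
from below on its orthogonal complement. Clearly
$\Nscr_A\subset\ker\Psi_T$, and we have to prove the opposite inclusion.

Let $z\in\ker\Psi_T$ and $0<T'<T$. For $0<s<T-T'$ the vector
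$z_s=({\rm e}^{-isH_A}z-z)/s$ belongs to the finite dimensional space
$\ker\Psi_{T'}$. Since $(H_A+i)^{-1}z_s$ converges as $s\to0$, so does
$z_s$. Hence $z\in\Dscr(H_A)$ and $H_Az\in\ker\Psi_{T'}$ for all $T'<T$.
Thus $\ker\Psi_T$ is invariant under $H_A$. It is therefore spanned by
eigenfunctions, and these vanish $\nu$-almost everywhere.
\end{proof}

We treat first the states whose frequencies lie on a line.

\begin{proposition}\label{lines}
Assume that $\theta$ equals $1$ on some interval of positive length.
Then there exists $c_0>0$ such that $Q_A(z)\geq c_0\|z\|^2$ for every
lattice line $A$ and every $z\in X_A$.
\end{proposition}

\begin{proof}
Put $m=\nu(\T^2)\int\theta^2\dd t$. If $B$ consists of one point, then
$Q_B(z)=m\|z\|^2$. Let $R$ be given by Proposition \ref{reduction} for
$\e=m/2$, and let $A=\xi_0+\Z w$. By the first part of Lemma
\ref{clusters},
\begin{equation}\label{lineweak}
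   Q_A(z)\geq\frac m2\|z\|^2-m\|\Pi_Fz\|^2\qquad(z\in X_A),
\end{equation}
where $F$ is finite, and empty if $|w|>R$. Only the lines with
$|w|\leq R$ remain to be considered.

An element of $X_A$ has the form $z(x)=e_{\xi_0}(x)f(w\cdot x)$, with $f$
defined on $\R/2\pi\Z$. In this representation $H_A-|\xi_0|^2$ acts as
\begin{equation}\label{hill}
   f\mapsto-|w|^2f''-2i(\xi_0\cdot w)f'+V_wf .
\end{equation}
Here $V_w\in L^\infty(\R/2\pi\Z)$ is the average of $V$ on the fibers of
the map $x\mapsto w\cdot x$. Moreover $\|z\|_\nu=\|f\|_{L^2(\nu_w)}$,
where $\nu_w$ is the image of $\nu$ under the same map. We can choose
$\xi_0\in A$ so that the integer $\xi_0\cdot w$ lies in $[0,|w|^2)$.
Consequently the lines with $|w|\leq R$ lead to only finitely many
different problems, and it suffices to prove the estimate for one fixed
line $A$.

A nonzero eigenfunction $f$ of \eqref{hill} is of class $C^1$. By
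uniqueness for ordinary differential equations its zeros are simple, so
they are finite in number. The Fourier coefficients $\widehat\nu(jw)$ of
$\nu_w$ tend to zero by Proposition \ref{shell}. By Wiener's lemma
$\nu_w$ has no atoms, and therefore $\Nscr_A=\{0\}$. The derivation of
\eqref{lineweak} is valid for cutoff functions supported in any interval
$(0,T)$, so that Lemma \ref{compact} applies to $A$. Thus
${\rm e}^{-itH_A}$ is exactly observable on $X_A$ in every time. As this
group is unitary, the same holds on the interval where $\theta=1$.
\end{proof}

The second assertion of Theorem \ref{th_main} rests on the following
construction.

\begin{lemma}\label{block}
Let $\eta>0$ and $K'<\log4$. There exists $D\geq1$ such that, for
arbitrarily large values of $\lambda=\sqrt n$, we can find
$u\in X_{S_n}$ and a trigonometric polynomial $P\geq0$, with frequencies
in $\{|k|\leq2D\lambda\}$, satisfying
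$$ \|u\|\geq\frac12,\qquad\widehat P(0)=1,\qquad
   \int_{\T^2}|u|^2P\dd x\leq\eta,$$
$$ |\widehat P(k)|+\big|\widehat{|u|^2P}(k)\big|\leq
   {\rm e}^{-K'L(\lambda)}\qquad(k\neq0).$$
\end{lemma}

\begin{proof}
Let $n$ be the product of the first $s$ primes congruent to $1$ modulo
$4$. Then $N=\#S_n=2^{s+2}$. The prime number theorem for arithmetic
progressions gives $\log n\sim s\log s$, so that $L(\lambda)\sim s/2$
and
\begin{equation}\label{manypoints}
   N={\rm e}^{(\log4+o(1))L(\lambda)}\qquad(s\to\infty).
\end{equation}
Polynomials are dense in $L^2([0,\infty),(1+t){\rm e}^{-t}\dd t)$.
Squaring and normalizing a real polynomial close to the indicator
function of $[0,\eta/4]$, we get a polynomial $\Phi\geq0$ such that
$$ \int_0^\infty\Phi(t){\rm e}^{-t}\dd t=1,\qquad
   \int_0^\infty t\Phi(t){\rm e}^{-t}\dd t\leq\frac\eta2 .$$
Put $D=1+\deg\Phi$ and $u=N^{-1/2}\sum_{\xi\in S_n}g_\xi e_\xi$, where
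the $g_\xi$ are independent standard complex Gaussian variables. For each
$x$ the variable $|u(x)|^2$ has density ${\rm e}^{-t}$. The covariance
of $u(x)$ and $u(y)$ is $\rho(x-y)$, where
$\rho=N^{-1}\sum_{\xi\in S_n}e_\xi$ is real.

Let $\Theta(t)$ be either $\Phi(t)$ or $t\Phi(t)$, and let
$c_0,\dots,c_D$ be its coefficients in the basis of Laguerre
polynomials. By the Hille--Hardy formula, $\Theta(|u(x)|^2)$ and
$\Theta(|u(y)|^2)$ have mean $c_0$ and covariance
$\sum_{j\geq1}c_j^2\rho(x-y)^{2j}$. The $k$-th Fourier coefficient $Y_k$
of $\Theta(|u|^2)-c_0$ therefore satisfies
$$ \mathbb E|Y_k|^2=\sum_{j=1}^Dc_j^2\,p_j(k),$$
where $p_j$ is the law of a sum of $2j$ independent uniformly
distributed points of $S_n$. We have $p_1(0)=1/N$, and $p_1(k)\leq2/N^2$
for $k\neq0$. Hence $p_j(0)\leq1/N$ and
$p_j(k)\leq p_{j-1}(k)/N+2/N^2$. By induction, $p_j(k)\leq4/N^2$ for
$k\neq0$.

It follows that $Y_0\to0$ in probability as $s\to\infty$. For $k\neq0$,
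$Y_k$ is a polynomial of degree at most $2D$ in Gaussian variables. By
hypercontractivity \cite[Chapter 5]{Janson},
$$ (\mathbb E|Y_k|^q)^{1/q}\leq C_Dq^D(\mathbb E|Y_k|^2)^{1/2}
   \leq Cq^D/N\qquad(q\geq2).$$
Markov's inequality with $q=\log\lambda$ shows that
$|Y_k|\leq C{\rm e}^3(\log\lambda)^D/N$ outside an event of probability
$\lambda^{-3}$. Since $Y_k=0$ for $|k|>2D\lambda$, this bound holds for
all $k\neq0$ simultaneously, with probability tending to one. Also
$\|u\|\to1$ in probability. In view of \eqref{manypoints} and of
$\log\log\lambda=o(L(\lambda))$, for large $s$ the function $u$ and
$P=\Phi(|u|^2)/\int\Phi(|u|^2)\dd x$ have all the required properties
with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
$1.$ Fix $T>0$ and $\theta\in C_c^\infty(0,T)$, with $0\leq\theta\leq1$
and $\theta=1$ on an interval. Let $c_0$ be as in Proposition
\ref{lines}. Let $R$ be given by Proposition \ref{reduction} for
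$\e=c_0/3$, and let $F$ be the finite set in the second part of Lemma
\ref{clusters}.

An $R$-cluster $B$ of $\Z^2$ outside $F$ is contained in a lattice line
$A$, and it is also an $R$-cluster of $A$. For $z\in X_B$, Propositions
\ref{reduction} and \ref{lines} applied to $A$ give
$$ Q_B(z)\geq Q_A(z)-\frac{c_0}3\|z\|^2\geq\frac{2c_0}3\|z\|^2 .$$
Now we apply Proposition \ref{reduction} to $\Z^2$. For every $z\in X$,
$$ Q_{\Z^2}(z)\geq\frac{2c_0}3\|z-\Pi_Fz\|^2-\frac{c_0}3\|z\|^2
   =\frac{c_0}3\|z\|^2-\frac{2c_0}3\|\Pi_Fz\|^2 .$$
Hence \eqref{weak} holds for $A=\Z^2$ and every $T>0$. The first
assertion follows from Lemma \ref{compact}.

$2.$ We obtain $\nu$ as an infinite product, in the manner of Kaufman
\cite{Kaufman}. Fix $K'\in(K,\log4)$ and put $G_0=1$. We define
inductively $G_m=G_{m-1}P_m$, where $u_m$, $P_m$ and $D_m$ are given by
Lemma \ref{block} with $\eta=1/m$ and
$\lambda=\lambda_m>\lambda_{m-1}$. We claim that, if $\lambda_m$ is
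large enough, then
\begin{align}
   &|\widehat G_m(k)-\widehat G_{m-1}(k)|\leq4^{-m}{\rm e}^{-KL(|k|)}
      \qquad(k\in\Z^2),\label{ind1}\\
   &\Big|\int_{\T^2}|u_j|^2(G_m-G_{m-1})\dd x\Big|\leq4^{-m}
      \qquad(1\leq j<m),\label{ind2}\\
   &\int_{\T^2}|u_m|^2G_m\dd x\leq\frac3m .\label{ind3}
\end{align}
Indeed, put $a=\sum_k|\widehat G_{m-1}(k)|$. The left side of
\eqref{ind1} is at most $a{\rm e}^{-K'L(\lambda_m)}$, and for large
$\lambda_m$ it vanishes unless $|k|\leq3D_m\lambda_m$. By \eqref{Lprop}
this gives \eqref{ind1}. It also gives \eqref{ind2}, since
$u_1,\dots,u_{m-1}$ are fixed trigonometric polynomials. The left side
of \eqref{ind3} is at most
$\widehat G_{m-1}(0)/m+a{\rm e}^{-K'L(\lambda_m)}$, and
$\widehat G_{m-1}(0)\leq\frac43$ by the earlier instances of
\eqref{ind1}. This proves the claim.

By \eqref{ind1}, the positive measures $G_m\dd x$ converge weakly to a
measure $\nu$ of mass at least $\frac23$, with
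$|\widehat\nu(k)|\leq{\rm e}^{-KL(|k|)}$ for $k\neq0$. By \eqref{ind2}
and \eqref{ind3}, $\|u_m\|_\nu^2\leq3/m+4^{-m}$. It remains to take
$\varphi_m=u_m/\|u_m\|$.
\end{proof}

For the plate we use the following result of Ammari and Tucsnak
\cite{AT}. Let $A_0$ be a positive invertible self-adjoint operator with
compact resolvent, and let $\mathcal C$ be a bounded operator from
$\Dscr(A_0^{1/2})$ to a Hilbert space. Assume that
$$ \mathbf G(s)=s\,\mathcal C(s^2+A_0)^{-1}\mathcal C^*$$
is bounded on the line ${\rm Re}\,s=1$. Then the equation
$\ddot p+A_0p+\mathcal C^*\mathcal C\dot p=0$ is exponentially stable in
the energy space if and only if there exist $T,c>0$ such that
\begin{equation}\label{ATobs}
   \int_0^T\|\mathcal C\dot q(t)\|^2\dd t\geq
   c\big(\|A_0^{1/2}q(0)\|^2+\|\dot q(0)\|^2\big)
\end{equation}
for all solutions of $\ddot q+A_0q=0$ with initial data in
$\Dscr(A_0)\times\Dscr(A_0^{1/2})$.

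\begin{proof}[Proof of Theorem \ref{th_plate}]
An eigenfunction vanishing $\nu$-almost everywhere produces an undamped
oscillation, so the condition is necessary. Suppose now that it holds.
Let $A_0$ be the square of the Dirichlet Laplacian on $\Omega$, and let
$\mathcal C$ be the restriction map from
$\Dscr(A_0^{1/2})\subset C(\overline\Omega)$ to $L^2(\nu)$. Denote by
$P_n$ the projection onto the eigenspace of $A_0^{1/2}$ for the
eigenvalue $n\geq1$. This eigenspace consists of restrictions to $\Omega$
of those elements of $X_{S_n}$ which are odd in each variable.

We have $\|\mathcal CP_nf\|_\nu\geq c\|P_nf\|_{L^2(\Omega)}$, with $c>0$
independent of $n$. For large $n$ this is Corollary \ref{cor_eig} with
$V=0$. For the finitely many other values of $n$ it follows from our
assumption. An undamped solution satisfies
$\dot q(t)=\sum_{n\geq1}({\rm e}^{int}f_n^++{\rm e}^{-int}f_n^-)$, with
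$f_n^\pm$ in the range of $P_n$. Its energy is proportional to
$\sum_{n,\pm}\|f_n^\pm\|^2_{L^2(\Omega)}$. Hence Parseval's identity in
time gives \eqref{ATobs} with $T=2\pi$.

It remains to estimate $\mathbf G$. Under either assumption of the
theorem, $\nu$ is dominated by a positive measure $\sigma$ satisfying
(F1). We apply Schur's test to the matrix
$(\widehat\sigma(\xi-\xi'))$ on $\Lambda(E,W)$. Each row has
$O(W^{2/3})$ entries with $|\xi-\xi'|<W^{1/3}$, and Corollary \ref{tail}
bounds the sum of the others. Thus
\begin{equation}\label{window}
   \Big\|\sum_{|n-E|\leq W}\mathcal CP_n\mathcal C^*\Big\|\leq
   C\Big(W^{\frac23}+W{\rm e}^{-cL(W^{1/3})}\Big)
   \qquad(E\in\R,\ W\geq1).
\end{equation}
For $s=1+iE$ we have
$$ \Big|\frac{s}{s^2+n^2}\Big|\leq\frac1{\sqrt{1+(n-|E|)^2}}
   \leq\sum_{j\geq0}2^{1-j}\,\mathbf 1_{\{|n-|E||\leq2^j\}} .$$
Since $\mathbf G(s)=\sum_n\frac{s}{s^2+n^2}\,\mathcal CP_n\mathcal C^*$
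and the operators $\mathcal CP_n\mathcal C^*$ are nonnegative, the
Cauchy--Schwarz inequality and \eqref{window} yield
$$ \|\mathbf G(1+iE)\|\leq C\sum_{j\geq0}
   \Big(2^{-j/3}+{\rm e}^{-cL(2^{j/3})}\Big)<\infty .$$
The bound does not depend on $E$, so that \eqref{plate} is exponentially
stable.
\end{proof}

\end{document}
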